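\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\detr}{\mathrm{det}^{\mathtt r}}

\title{Monotonicity of $L^2$--Alexander torsion under epimorphisms}
\author{Claude}
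\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If the group of a fibered knot surjects onto the group of another knot, then the simplicial volume of the first knot is at least that of the second. No condition is imposed on peripheral subgroups or on mapping degree. This settles the volume problem for epimorphisms of knot groups whenever the source is fibered. More generally, the full $L^2$--Alexander torsion of mapping tori of free groups is shown to be pointwise monotone under epimorphisms that respect the monodromy, for every real first cohomology class. In particular, the $L^2$--torsion of free-by-cyclic groups is monotone under such epimorphisms. The main tool is an inequality between Fuglede--Kadison determinants of Fox Jacobians, obtained by gradually unfolding a tree.
\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a connected irreducible orientable compact $3$-manifold whose boundary is empty or consists of incompressible tori. To every class $\phi\in H^1(N;\R)$, Dubois, Friedl, and L\"uck \cite{DFL} attach the \emph{full $L^2$--Alexander torsion} $\tau^{(2)}(N,\phi)$, extending an invariant of knots due to Li and Zhang \cite{LZ}. It is a function of $t\in\R_+$, defined up to a factor $t^r$ with $r\in\R$, and equality up to such a factor is written $\doteq$. This function records both the volume and the Thurston norm:
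\begin{enumerate}
\item Denote by $\Vol(N)$ the sum of the volumes of the hyperbolic pieces of $N$. By L\"uck and Schick \cite{LS},
\begin{equation}\label{eq-volume}
\tau^{(2)}(N,\phi)(1)=e^{\Vol(N)/6\pi}.
\end{equation}
\item By Liu \cite[Theorem 1.2]{Liu}, there is a \emph{leading coefficient} $C(N,\phi)\geq1$ such that every representative satisfies
\begin{equation}\label{eq-asymptotics}
\tau^{(2)}(N,\phi)(t)\sim C(N,\phi)\,t^{d_+}\ \ (t\to+\infty),\qquad
\tau^{(2)}(N,\phi)(t)\sim C(N,\phi)\,t^{d_-}\ \ (t\to0+),
\end{equation}
where $d_+-d_-$ equals the Thurston norm $x_N(\phi)$.
\end{enumerate}

Neither the volume nor the Thurston norm can increase along a proper map of nonzero degree. A circle of problems going back to J.~Simon asks whether a mere epimorphism of knot groups has the same effect, see \cite[Problem 1.12]{Kirby} and \cite{SW,AL}. Agol and Liu \cite{AL} proved that a knot group has only finitely many knot groups as quotients, and along the way they bounded the volume of the target by a multiple of the presentation length of the source. The inequality of genera is elementary for a fibered source. It was extended with $L^2$--methods by Friedl and L\"uck \cite{FL}, and the general case has recently been announced by S\'anchez-Peralta \cite{SP}.

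The inequality of volumes has resisted even for fibered knots. Apart from special families, it has been available, as far as we know, only when the epimorphism comes from a proper map of nonzero degree, so that Gromov's inequality \cite{Gromov} applies. An epimorphism need not respect peripheral subgroups, and when it does, it may kill the longitude. In the latter case the fundamental class is sent to zero, and pulling back the volume class gives no information.

This paper proves the inequality for every fibered source.

\begin{theorem}\label{main-knots}
Let $K_1$ and $K_0$ be knots in $S^3$, with $K_1$ fibered. If there is an epimorphism $\pi_1(S^3\setminus K_1)\to\pi_1(S^3\setminus K_0)$, then
$$\Vol(S^3\setminus K_1)\,\geq\,\Vol(S^3\setminus K_0).$$
\end{theorem}

In fact the entire torsion function is monotone, in the direction of every cohomology class, fibered or not.

\begin{theorem}\label{main-manifolds}
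Let $N_1$ and $N_0$ be connected irreducible orientable compact $3$-manifolds with nonempty incompressible toral boundary, and let $f:\pi_1(N_1)\to\pi_1(N_0)$ be an epimorphism. Suppose that some fibered class of $N_1$ lies in $f^*H^1(N_0;\Z)$. Then the following statements hold for every $\phi\in H^1(N_0;\R)$.
\begin{enumerate}
\item There are representatives of the two torsions such that, for all $t\in\R_+$,
$$\tau^{(2)}(N_1,f^*\phi)(t)\,\geq\,\tau^{(2)}(N_0,\phi)(t).$$
\item $\Vol(N_1)\geq\Vol(N_0)$.
\item $x_{N_1}(f^*\phi)\geq x_{N_0}(\phi)$. If these norms are equal, then $C(N_1,f^*\phi)\geq C(N_0,\phi)$.
\end{enumerate}
The hypothesis on $f$ is automatic if $N_1$ is fibered and $b_1(N_1)=b_1(N_0)$.
\end{theorem}

The norm inequality in (3) belongs to the line of work \cite{FL,SP}. It is listed because it falls out of (1).

Both theorems come from a statement about free groups. For an injective endomorphism $\varphi$ of a finitely generated free group $F$, write
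$$G_\varphi=\langle F,\mu\mid \mu x\mu^{-1}=\varphi(x),\ x\in F\rangle$$
for its mapping torus. When $\varphi$ is an automorphism, this is a free-by-cyclic group.

\begin{theorem}\label{main-groups}
Let $\varphi_1$ and $\varphi_0$ be injective endomorphisms of finitely generated free groups $F_1$ and $F_0$. Let $q:F_1\to F_0$ be an epimorphism with $q\varphi_1=\varphi_0q$, and denote by $f:G_{\varphi_1}\to G_{\varphi_0}$ the induced epimorphism. Then for every $\xi\in H^1(G_{\varphi_0};\R)$ and every $t\in\R_+$, the representatives \eqref{eq-representative} satisfy
$$\tau^{(2)}(G_{\varphi_1},f^*\xi)(t)\,\geq\,\tau^{(2)}(G_{\varphi_0},\xi)(t).$$
In particular, the $L^2$--torsions satisfy $-\rho^{(2)}(G_{\varphi_1})\geq-\rho^{(2)}(G_{\varphi_0})$.
\end{theorem}

In view of \eqref{eq-volume}, the number $-6\pi\rho^{(2)}(G_\varphi)$ is regarded as a volume for $G_\varphi$, see \cite[Chapter 7]{Lueck} and \cite{Clay}; the twisted version is studied in \cite{FK}. Theorem \ref{main-groups} gives this volume a functorial property that was missing. The closest earlier result known to us is the theorem of Agol and Ren \cite{AR} that simplicial volume is monotone under ribbon concordance of fibered knots. It concerns a different relation between knots, and our method is independent of theirs.

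\begin{remark}
We do not settle the volume problem for arbitrary knots. Our argument needs the source to be a mapping torus of a free group. It gives nothing for a non-fibered source, unless the hypothesis of Theorem \ref{main-manifolds} can be arranged in a finite cover of the target and the induced cover of the source. In that situation the volume inequality follows by multiplicativity.
\end{remark}

We now describe the ingredients of the proof. Fuglede--Kadison determinants are not monotone under passing to a quotient group, in either direction, so some feature of the matrices at hand must be used (see Section \ref{Sec-example}).

The first ingredient removes the stable letter. Let $J_n$ be the Fox Jacobian of $\varphi^n$. By a theorem of Haagerup and Schultz, the $L^2$--torsion of $G_\varphi$ is determined by the exponential growth rate of $\det(1+J_nJ_n^*)$, where the determinant is taken over the free group. It therefore suffices to compare these determinants for each fixed $n$. Choose a basis $S\sqcup Y$ of $F_1$ such that $q$ kills $Y$ and takes $S$ to a basis of $F_0$. We discard the derivatives with respect to $Y$, and show in Theorem \ref{Jacobian} that what remains has a larger determinant over $F_1$ than over $F_0$.

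The second ingredient is a finite-dimensional inequality. The rows of a Fox Jacobian are paths in a tree, so all of its finite minors are $0$ or $\pm1$. If such a matrix is deformed by a variable $z$ on the unit circle, each nonzero minor becomes a nonzero integral Laurent polynomial, whose Mahler measure is at least $1$. Hence the determinant can only go up on logarithmic average. The same bound on Mahler measures is behind the inequality $C(N,\phi)\geq1$ in \cite{Liu}.

Since a free group has no F{\o}lner sets, inequalities for finite submatrices cannot simply be averaged. The third ingredient gets around this. We view the letters of $Y$ as loops attached to the Cayley tree of $F_0$, and unfold a sparse family of them at a time. After each step the picture is again a tree with loops, so the finite inequality remains applicable, and the error is proportional to the number of loops unfolded, with a constant as small as we please. The idea of reaching a tree through covers while monitoring a counting function at every step appears in Csikv\'ari's work on matchings \cite{Csikvari}, and Theorem \ref{Jacobian} is akin to the monotonicity properties of Lyons' tree entropy \cite{Lyons}. We use no result from those papers.

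Section \ref{Sec-prelim} fixes notation. Section \ref{Sec-growth} expresses the torsion as a growth rate. Section \ref{Sec-tree} contains the finite inequality, and Section \ref{Sec-unfolding} carries out the unfolding. The theorems above are proved in Section \ref{Sec-proofs}, and Section \ref{Sec-example} gives examples.

\section{Preliminaries}\label{Sec-prelim}

General references for this section are \cite{Lueck} and \cite{DFL}.

\subsection{Determinants}
Let $\A$ be a von Neumann algebra with a faithful normal tracial state, such as $\C$ or a group von Neumann algebra $\N(G)$. For a square matrix $T$ over $\A$, let $\Tr T$ be the sum of the traces of the diagonal entries, and put $\|T\|_1=\Tr|T|$. If $\nu$ is the spectral measure of $|T|$ with respect to $\Tr$, the \emph{regular Fuglede--Kadison determinant} is
$$\detr_\A(T)=\exp\int_{[0,\infty)}\log\lambda\,d\nu(\lambda)\ \in\ [0,+\infty).$$
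It is multiplicative, and it is unchanged under trace-preserving inclusions of algebras. For a rectangular matrix $B$ over $\A$, we write
$$\Delta_\A(B)=\log\detr_\A(1+BB^*)=\Tr\log(1+BB^*)\ \in\ [0,+\infty).$$
We abbreviate $\Delta_{\N(G)}$ to $\Delta_G$, and omit the subscript when the algebra is clear.

\begin{lemma}\label{submatrix}
If $B'$ is a submatrix of $B$, then $\Delta(B')\leq\Delta(B)$.
\end{lemma}

\begin{proof}
Deleting columns decreases $BB^*$, and the logarithm is operator monotone. The same applies to rows, since $\Delta(B)=\Delta(B^*)$.
\end{proof}

Suppose that $K>1$ and $1+\|B\|^2\leq K$. Put $\theta=1-K^{-1}$ and $X=1-K^{-1}(1+BB^*)$. Then $0\leq X\leq\theta$, and
\begin{equation}\label{eq-series}
\Delta(B)=\Tr(1)\cdot\log K-\sum_{k\geq1}\frac1k\Tr X^k.
\end{equation}

\begin{lemma}\label{tail}
Let $B$ and $B'$ be matrices of the same size with $1+\|B\|^2\leq K$ and $1+\|B'\|^2\leq K$. Define $X$ and $X'$ as above. For every integer $D\geq1$,
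$$\Big|\,\Delta(B)-\Delta(B')+\sum_{k=1}^D\frac1k\Tr\big(X^k-X'^k\big)\Big|\,\leq\,K\theta^D\,\|X-X'\|_1.$$
\end{lemma}

\begin{proof}
The identity $X^k-X'^k=\sum_{j=0}^{k-1}X^j(X-X')X'^{k-1-j}$ gives
$$|\Tr(X^k-X'^k)|\leq k\theta^{k-1}\|X-X'\|_1.$$
Now use \eqref{eq-series} and $\sum_{k>D}\theta^{k-1}=K\theta^D$.
\end{proof}

\subsection{Twists and Fox derivatives}
For a homomorphism $\xi:G\to\R$ and $t\in\R_+$, denote by $\kappa(\xi,t)$ the automorphism of the ring $\R G$ with $g\mapsto t^{\xi(g)}g$. It acts on matrices entrywise.

Let $F$ be free with a finite basis $\mathcal X$. For $w\in F$ and $x\in\mathcal X$, the Fox derivative of the reduced word $w$ is
\begin{equation}\label{eq-Fox}
\frac{\partial w}{\partial x}=\sum_{w=w'xw''}w'\ -\sum_{w=w'x^{-1}w''}w'x^{-1},
\end{equation}
where the sums run over the occurrences of $x$ and of $x^{-1}$ in $w$. The Jacobian of an endomorphism $\varphi$ is the matrix $J_\varphi=(\partial\varphi(x)/\partial x')_{x,x'\in\mathcal X}$ over $\Z F$. The chain rule gives
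\begin{equation}\label{eq-chain}
J_{\varphi^{n+1}}=\varphi(J_{\varphi^n})\,J_\varphi.
\end{equation}

\subsection{Mapping tori}
Let $\varphi$ be injective and put $G=G_\varphi$. The presentation complex with generators $\mathcal X\cup\{\mu\}$ and relators $\mu x\mu^{-1}\varphi(x)^{-1}$, for $x\in\mathcal X$, is aspherical. For $\xi\in H^1(G;\R)$, apply $\kappa(\xi,t)$ to the boundary matrices of its universal cover and let them act on $\ell^2(G)$. The torsion $\tau^{(2)}(G,\xi)(t)$ is the exponential of minus the $L^2$--torsion of the resulting Hilbert complex, provided this complex is weakly acyclic and of determinant class. In particular $\rho^{(2)}(G)=-\log\tau^{(2)}(G,\xi)(1)$.

The circle labeled $\mu$ is a subcomplex, whose only differential $\kappa(\xi,t)(\mu-1)$ has determinant $\max\{1,t^{\xi(\mu)}\}$. The only differential of the quotient complex is $\kappa(\xi,t)(\mu\cdot1-J_\varphi)$. We shall see in Proposition \ref{growth} that its regular determinant is positive. By the sum formula \cite[Theorem 3.35]{Lueck}, the torsion is therefore defined, and after removing a power of $t$ it is represented by
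\begin{equation}\label{eq-representative}
\tau^{(2)}(G,\xi)(t)=\frac{\detr_{\N(G)}\big(1-\kappa(\xi,t)(\mu^{-1}J_\varphi)\big)}{\max\{1,t^{-\xi(\mu)}\}}.
\end{equation}
We always use this representative. It does not depend on $\mathcal X$. Indeed, a change of basis with Jacobian $P$ replaces $J_\varphi$ by $\varphi(P)J_\varphi P^{-1}$, and thus conjugates $\mu^{-1}J_\varphi$ by $P$.

\section{Torsion as a growth rate}\label{Sec-growth}

In this section the numerator of \eqref{eq-representative} is expressed through determinants over the free group. Related formulas for determinants in terms of Lyapunov exponents can be found in \cite{Deninger}.

We need two facts about an element $T$ of a $\mathrm{II}_1$ factor.
\begin{itemize}
\item There is a compactly supported measure $\beta_T$ on $\C$, the \emph{Brown measure}, such that $\log\detr(1-zT)=\int\log|1-zw|\,d\beta_T(w)$ for all $z\in\C$, the value $-\infty$ being allowed \cite{Brown}.
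\item The operators $((T^n)^*T^n)^{1/2n}$ converge strongly to a positive operator, whose spectral measure is the image of $\beta_T$ under $w\mapsto|w|$ \cite[Theorem 8.1]{HS}.
\end{itemize}
These apply to square matrices over any $\N(G)$, because $\N(G)$ sits in the $\mathrm{II}_1$ factor $\N(G*\Z*\Z)$. With our normalization of the trace, the total mass of $\beta_T$ is the size of the matrix.

\begin{proposition}\label{growth}
Let $G=G_\varphi$, $\xi\in H^1(G;\R)$, and $t\in\R_+$. Then
$$\log\detr_{\N(G)}\big(1-\kappa(\xi,t)(\mu^{-1}J_\varphi)\big)=\lim_{n\to\infty}\frac1{2n}\,\Delta_F\Big(t^{-n\xi(\mu)}\,\kappa(\xi,t)(J_{\varphi^n})\Big)\ \geq\ 0.$$
\end{proposition}

\begin{proof}
Put $T=\kappa(\xi,t)(\mu^{-1}J_\varphi)$. For $z$ in the unit circle $\T$, there is a trace-preserving automorphism of $\N(G)$ that fixes $F$ and sends $\mu$ to $z^{-1}\mu$. It takes $T$ to $zT$, so $\detr(1-zT)$ is independent of $z\in\T$. Average over $\T$ and apply Jensen's formula. As the integrand is bounded above, Tonelli's theorem gives
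$$\log\detr(1-T)=\int\log^+|w|\,d\beta_T(w).$$

Let $\nu_n$ be the spectral measure of $((T^n)^*T^n)^{1/2n}$. These measures are supported in $[0,\|T\|]$, and they converge weakly to the image of $\beta_T$ under $w\mapsto|w|$. The function $\frac1{2n}\log(1+\lambda^{2n})$ differs from $\log^+\lambda$ by at most $\frac{\log2}{2n}$. Hence
$$\frac1{2n}\Delta_G(T^n)=\int\frac1{2n}\log(1+\lambda^{2n})\,d\nu_n(\lambda)\ \longrightarrow\ \int\log^+|w|\,d\beta_T(w).$$

Finally, \eqref{eq-chain} and the relations of $G$ give $(\mu^{-1}J_\varphi)^n=\mu^{-n}J_{\varphi^n}$. So $T^n$ is the product of the unitary $\mu^{-n}$ and the matrix $t^{-n\xi(\mu)}\kappa(\xi,t)(J_{\varphi^n})$, whose entries lie in $\R F$. The unitary factor does not affect $\Delta$.
\end{proof}

\section{Paths in a tree}\label{Sec-tree}

An integer matrix is \emph{totally unimodular} if each of its square minors is $0$, $1$, or $-1$. The following example is classical.

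\begin{lemma}\label{unimodular}
Take a finite tree with oriented edges, a finite list of edge paths in it, and a set of its edges. Form the matrix whose entry at a path $\gamma$ and an edge $e$ is the signed number of times that $\gamma$ crosses $e$. This matrix is totally unimodular.
\end{lemma}

\begin{proof}
Consider the minor given by paths $\gamma_1,\dots,\gamma_r$ and distinct edges $e_1,\dots,e_r$. Collapse all other edges, leaving a tree with $r+1$ vertices. The boundary map identifies its group of $1$-chains with the group $L$ of $0$-chains of degree zero. It sends $\gamma_i$ to $b_i-a_i$, where $a_i$ and $b_i$ are the endpoints of $\gamma_i$. If the minor is nonzero, these $r$ vectors are linearly independent. The pairs $\{a_i,b_i\}$ then form a spanning tree on the $r+1$ vertices, so the vectors generate $L$, and the minor is $\pm1$.
\end{proof}

Below, $dz$ denotes the Haar probability measure on $\T$.

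\begin{lemma}\label{twist}
Let $M(z)$ be a finite matrix over $\Z[z,z^{-1}]$ such that $M(1)$ is totally unimodular. Let $D_1$ and $D_2$ be positive diagonal matrices, and put $B(z)=D_1M(z)D_2$. Then
$$\int_\T\Delta_\C(B(z))\,dz\ \geq\ \Delta_\C(B(1)).$$
\end{lemma}

\begin{proof}
Let $\alpha$ run over the pairs consisting of a set of rows and a set of columns of equal size, including the empty pair. Write $m_\alpha(z)$ for the corresponding minor of $M(z)$. By the Cauchy--Binet formula,
$$\det\big(1+B(z)B(z)^*\big)=\sum_\alpha\omega_\alpha\,|m_\alpha(z)|^2,$$
where the weights $\omega_\alpha>0$ depend only on $D_1$ and $D_2$. Let $\mathcal B$ be the set of $\alpha$ with $m_\alpha(1)\neq0$. By total unimodularity, the value of the sum at $z=1$ is $Z=\sum_{\alpha\in\mathcal B}\omega_\alpha$. Dropping the terms outside $\mathcal B$ and using the concavity of the logarithm, we obtain
$$\Delta_\C(B(z))\ \geq\ \log Z+\sum_{\alpha\in\mathcal B}\frac{\omega_\alpha}{Z}\,\log|m_\alpha(z)|^2.$$
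For $\alpha\in\mathcal B$, the minor $m_\alpha$ is a nonzero element of $\Z[z,z^{-1}]$. By Jensen's formula, $\int_\T\log|m_\alpha(z)|\,dz$ is at least the logarithm of the absolute value of its leading coefficient, and hence is nonnegative. Integrating completes the proof.
\end{proof}

\section{Monotonicity of Jacobian determinants}\label{Sec-unfolding}

The following inequality is the heart of the paper. It involves arbitrary words, and no endomorphism.

\begin{theorem}\label{Jacobian}
Let $F$ be free with finite basis $S\sqcup Y$, let $F_0$ be free with basis $S$, and let $q:F\to F_0$ be the retraction that kills $Y$. Let $\xi:F\to\R$ be a homomorphism vanishing on $Y$. Given $w_1,\dots,w_m\in F$ and $c,t\in\R_+$, put
$$B=c\cdot\kappa(\xi,t)\left(\frac{\partial w_i}{\partial s}\right)_{1\leq i\leq m,\ s\in S}.$$
Then
$$\Delta_F(B)\ \geq\ \Delta_{F_0}(q(B)).$$
\end{theorem}

We may assume that $m\geq1$ and that $S$ and $Y$ are nonempty, as otherwise there is nothing to prove. The following notation is fixed for the whole section. Let $r=|S|+|Y|$, and let $\ell\geq1$ bound the word lengths of the $w_i$. Choose $K>1$ such that $1+\|\pi(B)\|^2\leq K$ for every unitary representation $\pi$ of $F$. This is possible because $\|\pi(B)\|$ is at most the sum of the absolute values of all coefficients in $B$. Put
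$$\theta=1-K^{-1},\qquad X=1-K^{-1}(1+BB^*).$$
Thus $X$ is an $m\times m$ matrix over $\R F$, and the group elements occurring in it have length at most $2\ell$.

\subsection{Labeled covers}
Let $V$ be a finite transitive right $F$-set. Its Schreier graph $\Gamma_V$ has vertex set $V$ and an edge $(v,x)$ from $v$ to $vx$, for each $v\in V$ and $x\in S\sqcup Y$. This graph is a finite cover of the rose. Denote by $\gamma(v,g)$ the path from $v$ spelled by the reduced word $g$.

A \emph{labeling} assigns to each edge a unitary element of a tracial von Neumann algebra $\A$. It determines a unitary representation $\pi$ of $F$ by $V\times V$ matrices over $\A$, as follows. The only nonzero entry of $\pi(g)$ in row $v$ is in column $vg$, and it is the product of the labels along $\gamma(v,g)$. An edge crossed backwards contributes the inverse of its label.

\begin{lemma}\label{perturbation}
There is a constant $C$, depending only on $X$, with the following property. If two labelings of $\Gamma_V$ agree outside a set $P$ of edges, then their representations satisfy
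$$\|\pi(X)-\pi'(X)\|_1\leq C\,|P|.$$
\end{lemma}

\begin{proof}
For a generator $x$ or its inverse, $\pi(x)-\pi'(x)$ has at most $|P|$ nonzero entries, each of norm at most $2$. So its trace norm is at most $2|P|$. Telescoping gives $\|\pi(g)-\pi'(g)\|_1\leq2|g||P|$ for $g\in F$. We can take $C$ to be $4\ell$ times the sum of the absolute values of all coefficients in $X$.
\end{proof}

\subsection{Partial unfoldings}

\begin{definition}
A \emph{stage} is a pair $(V,I)$, where $V$ is as above and $I$ is a set of edges of $\Gamma_V$ of the form $(v,y)$ with $y\in Y$ and $vy=v$. The members of $I$ are the \emph{folded loops}. The graph $\Gamma_V\setminus I$ is the \emph{active graph}, and $|I|/|V|$ is the \emph{density} of the stage.
\end{definition}

Let $\Lambda$ be the free group on the set of edges of $\Gamma_V$. Label each active edge by the corresponding generator in $\N(\Lambda)$, and each folded loop by $1$. Call the resulting representation $\pi_I$, and define
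$$\Phi(V,I)=\frac1{|V|}\,\Delta_\Lambda(\pi_I(B)).$$
By \eqref{eq-series},
\begin{equation}\label{eq-Phi}
\Phi(V,I)=m\log K-\sum_{k\geq1}\frac1k\cdot\frac{\Tr\pi_I(X^k)}{|V|},
\end{equation}
and the $k$-th term is at most $m\theta^k/k$ in absolute value. For $g\in F$, the number $\Tr\pi_I(g)$ counts the vertices $v$ for which $\gamma(v,g)$, after the folded loops are erased from it, is a null-homotopic closed path in the active graph.

\begin{lemma}\label{stages}\
\begin{enumerate}
\item For the stage with one vertex and all $Y$-loops folded, $\Phi=\Delta_{F_0}(q(B))$.
\item For every stage and every $L$, there is a stage with the same density and the same value of $\Phi$ whose active graph has girth greater than $L$.
\item Along any sequence of stages whose densities tend to $0$, $\Phi$ tends to $\Delta_F(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the representation $\pi_I$ is $q$ followed by the inclusion of $F_0$ in $\N(\Lambda)$.

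For (2), the fundamental group of the active graph is residually finite, so this graph has a connected finite cover of girth greater than $L$. At each vertex of the cover, attach a copy of every folded loop based at its image. The result is a finite cover of the rose, and we declare the attached loops folded. The density is unchanged. A path is closed and null-homotopic exactly when its projection is. So the normalized traces in \eqref{eq-Phi} are unchanged as well.

For (3), let $g\neq1$. If $\gamma(v,g)$ meets no folded loop, it is a nonempty reduced path in the active graph, and $v$ is not counted by $\Tr\pi_I(g)$. The edge at any given position of $\gamma(v,g)$ determines $v$. Therefore $0\leq\Tr\pi_I(g)\leq|g||I|$. It follows that $\Tr\pi_I(X^k)/|V|$ tends to the trace of $X^k$ over $\N(F)$, for each $k$. Dominated convergence in \eqref{eq-Phi} finishes the proof.
\end{proof}

\subsection{Unfolding a sparse set of loops}
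Fix an integer $D\geq1$, and put
$$R=2\ell(D+1),\qquad L=2(R+\ell)+1.$$
Distances between vertices are measured in $\Gamma_V$. They are the same in the active graph.

\begin{lemma}\label{step}
Let $(V,I)$ be a stage whose active graph has girth greater than $L$. Let $P\subset I$ be a set of folded loops, any two of which have base vertices at distance greater than $L$. Then
$$\Phi(V,I\setminus P)\ \geq\ \Phi(V,I)-2CK\theta^D\cdot\frac{|P|}{|V|}.$$
\end{lemma}

\begin{proof}
For $p\in P$ and $z\in\T$, label $p$ by $z$ and every other edge by $1$. This gives a representation $\pi_{p,z}$ of $F$ on $\C^V$. Define the real number
$$\sigma_p=\sum_{k=1}^D\frac1k\int_\T\Tr\big(\pi_{p,z}(X^k)-\pi_{p,1}(X^k)\big)\,dz.$$

\emph{Step 1: the loops of $P$ contribute separately.}
Let $g\in F$ have length at most $L$, and let $v\in V$. The edges of $\gamma(v,g)$ outside $I$ span a tree, by the assumption on the girth. Moreover, $\gamma(v,g)$ uses at most one loop of $P$. Consequently, $v$ is counted by $\Tr\pi_I(g)$ exactly when $\gamma(v,g)$ is closed. It is counted by $\Tr\pi_{I\setminus P}(g)$ exactly when, in addition, the signed number $e_p(v)$ of crossings of $p$ is zero for all $p\in P$. On the other hand, $\Tr\pi_{p,z}(g)$ is the sum of $z^{e_p(v)}$ over the vertices $v$ with $vg=v$. Since $e_p(v)$ is nonzero for at most one $p$, we get
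$$\Tr\pi_{I\setminus P}(g)-\Tr\pi_I(g)=\sum_{p\in P}\int_\T\Tr\big(\pi_{p,z}(g)-\pi_{p,1}(g)\big)\,dz.$$
For $k\leq D$, every group element occurring in $X^k$ has length at most $2\ell D\leq L$. Lemmas \ref{tail} and \ref{perturbation}, applied to $\pi_{I\setminus P}(B)$ and $\pi_I(B)$, now give
\begin{equation}\label{eq-separate}
|V|\cdot\big(\Phi(V,I\setminus P)-\Phi(V,I)\big)\ \geq\ -\sum_{p\in P}\sigma_p-CK\theta^D|P|.
\end{equation}
It remains to show that $\sigma_p\leq CK\theta^D$ for each $p\in P$.

\emph{Step 2: localization near one loop.}
Let $v_0$ be the base vertex of $p$. The rows of $\pi_{p,z}(B)$ are indexed by the pairs $(v,i)$ with $v\in V$ and $1\leq i\leq m$. Let $E$ be the set of pairs with $d(v,v_0)\leq R$, and let $B_E(z)$ be the submatrix formed by these rows. Then
$$X_E(z)=1-K^{-1}\big(1+B_E(z)B_E(z)^*\big)$$
is the principal submatrix of $\pi_{p,z}(X)$ indexed by $E$.

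The entry of $\pi_{p,z}(X)$ in position $((v,i),(v',i'))$ vanishes unless $d(v,v')\leq2\ell$. It is independent of $z$ unless $d(v,v_0)\leq2\ell$. Expand $\Tr\pi_{p,z}(X)^k$ as a sum over closed chains of $k$ indices. If $k\leq D$, a term that depends on $z$ has all its vertices within distance $2\ell+2\ell D=R$ of $v_0$. Hence
\begin{equation}\label{eq-local}
\sigma_p=\sum_{k=1}^D\frac1k\int_\T\Tr\big(X_E(z)^k-X_E(1)^k\big)\,dz.
\end{equation}
Taking a principal submatrix does not increase the trace norm, so $\|X_E(z)-X_E(1)\|_1\leq C$ by Lemma \ref{perturbation}.

\emph{Step 3: the finite inequality.}
The ball of radius $R+\ell$ about $v_0$ spans a tree $\mathcal T$ in the active graph, since the girth exceeds $L$. For $(v,i)\in E$, the path $\gamma(v,w_i)$ runs in $\mathcal T$, apart from folded loops. The columns of $B_E(z)$ are indexed by the $S$-edges $(u,s)$ of $\Gamma_V$. Those outside $\mathcal T$ are zero, and we discard them.

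By \eqref{eq-Fox}, the entry of $B_E(z)$ in row $(v,i)$ and column $(u,s)$ is a sum over the crossings of the edge $(u,s)$ by $\gamma(v,w_i)$. A crossing contributes $\pm c\,t^{\xi(g)}z^e$. Here the sign records its direction, $g$ is the prefix of $w_i$ that appears in \eqref{eq-Fox}, so that $vg=u$, and $e$ is the signed number of times that $\gamma(v,g)$ crosses $p$.

Choose a function $h$ on the vertices of $\mathcal T$ with $h(ux)-h(u)=\xi(x)$ for every edge $(u,x)$ of $\mathcal T$. The same equation holds for the folded loops, because $\xi$ vanishes on $Y$. Thus $\xi(g)=h(u)-h(v)$ in each of the contributions above. We conclude that
$$B_E(z)=D_1\,M(z)\,D_2,$$
where $D_1$ and $D_2$ are diagonal with entries $c\,t^{-h(v)}$ and $t^{h(u)}$, and $M(z)$ is a matrix over $\Z[z,z^{-1}]$. The entries of $M(1)$ are the signed crossing numbers of the $S$-edges of $\mathcal T$ by paths in $\mathcal T$, namely the paths $\gamma(v,w_i)$ with the folded loops erased. By Lemma \ref{unimodular}, $M(1)$ is totally unimodular. Lemma \ref{twist}, Lemma \ref{tail}, and \eqref{eq-local} therefore give
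$$0\ \leq\ \int_\T\big(\Delta_\C(B_E(z))-\Delta_\C(B_E(1))\big)\,dz\ \leq\ -\sigma_p+CK\theta^D.$$
Together with \eqref{eq-separate}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Jacobian}]
Fix $D$, and hence $L$. We construct stages $(V_j,I_j)$, with densities $\delta_j$ and values $\Phi_j$. The initial stage is the one in Lemma \ref{stages}(1), so $\delta_0=|Y|$ and $\Phi_0=\Delta_{F_0}(q(B))$.

Given the $j$-th stage, use Lemma \ref{stages}(2) to replace it by a stage $(V,I)$ with the same density and value whose active graph has girth greater than $L$. Choose $P\subset I$ maximal subject to the separation condition of Lemma \ref{step}, and let the next stage be $(V,I\setminus P)$.

A ball of radius $L$ in $\Gamma_V$ has at most $(2r+1)^L$ vertices, and each vertex carries at most $r$ folded loops. By maximality, $|P|\geq\epsilon|I|$, where $\epsilon=r^{-1}(2r+1)^{-L}$. So $\delta_{j+1}\leq(1-\epsilon)\delta_j$, and the densities tend to $0$. By Lemma \ref{step},
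$$\Phi_{j+1}\geq\Phi_j-2CK\theta^D(\delta_j-\delta_{j+1}).$$
These errors telescope. Letting $j\to\infty$ and using Lemma \ref{stages}(3), we find
$$\Delta_F(B)\ \geq\ \Delta_{F_0}(q(B))-2CK|Y|\,\theta^D.$$
The constants $C$, $K$, and $\theta<1$ do not depend on $D$. The theorem follows by letting $D\to\infty$.
\end{proof}

\section{Epimorphisms of mapping tori}\label{Sec-proofs}

\subsection{Free groups}

\begin{proof}[Proof of Theorem \ref{main-groups}]
By Nielsen's method \cite[Proposition I.2.12]{LyS}, $F_1$ has a basis $S\sqcup Y$ such that $q$ kills $Y$ and maps $S$ bijectively onto a basis of $F_0$. Identify the latter basis with $S$, and use these bases to form Jacobians. Write $\mu$ for both stable letters. Put $\xi_1=f^*\xi$, so that $\xi_1(\mu)=\xi(\mu)$ and $\xi_1$ vanishes on $Y$.

Fix $t\in\R_+$ and $n\geq1$. Put $c=t^{-n\xi(\mu)}$ and
$$B=c\cdot\kappa(\xi_1,t)\left(\frac{\partial\varphi_1^n(s')}{\partial s}\right)_{s',s\in S}.$$
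This is a submatrix of $c\,\kappa(\xi_1,t)(J_{\varphi_1^n})$. For $w\in F_1$ and $s\in S$, the chain rule gives $q(\partial w/\partial s)=\partial q(w)/\partial s$. Since $q(\varphi_1^n(s'))=\varphi_0^n(s')$, it follows that
$$q(B)=c\,\kappa(\xi,t)(J_{\varphi_0^n}).$$
By Lemma \ref{submatrix} and Theorem \ref{Jacobian},
$$\Delta_{F_1}\big(c\,\kappa(\xi_1,t)(J_{\varphi_1^n})\big)\ \geq\ \Delta_{F_1}(B)\ \geq\ \Delta_{F_0}\big(c\,\kappa(\xi,t)(J_{\varphi_0^n})\big).$$
Divide by $2n$ and let $n\to\infty$. By Proposition \ref{growth}, the numerator of \eqref{eq-representative} for $(G_{\varphi_1},\xi_1)$ is at least the numerator for $(G_{\varphi_0},\xi)$. The two denominators are equal. This proves the asserted inequality, and the statement about $\rho^{(2)}$ is the case $t=1$.
\end{proof}

\subsection{Three-manifolds and knots}

\begin{proof}[Proof of Theorem \ref{main-manifolds}]
Choose $\psi\in H^1(N_0;\Z)$ such that $f^*\psi$ is fibered. After dividing by an integer, we may assume that $\psi$ is primitive. Then $f^*\psi$ is primitive too, since $f$ is onto. Its fiber is a connected compact surface with nonempty boundary, so $F_1=\ker f^*\psi$ is a finitely generated free group.

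The group $F_0=\ker\psi$ equals $f(F_1)$, so it is finitely generated. By Stallings' theorem \cite{Stallings}, $N_0$ fibers over the circle with fiber group $F_0$. The fiber has nonempty boundary, because $N_0$ does. Hence $F_0$ is free.

Choose $\mu_1\in\pi_1(N_1)$ with $f^*\psi(\mu_1)=1$, and put $\mu_0=f(\mu_1)$. Let $\varphi_i$ be the automorphism of $F_i$ given by conjugation by $\mu_i$. Then $\pi_1(N_i)=G_{\varphi_i}$, and $f$ is induced by the epimorphism $q=f|_{F_1}$, which satisfies $q\varphi_1=\varphi_0q$.

The manifold $N_i$ is aspherical, and the Whitehead group of $G_{\varphi_i}$ vanishes \cite{Waldhausen}. So $N_i$ is simple homotopy equivalent to the presentation complex of $G_{\varphi_i}$, and the two have the same $L^2$--Alexander torsions \cite{DFL}. Statement (1) now follows from Theorem \ref{main-groups}.

Statement (2) follows from (1) at $t=1$, by \eqref{eq-volume}.

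For (3), let $d_\pm^{(i)}$ be the exponents in \eqref{eq-asymptotics} for the two representatives in (1). Letting $t\to+\infty$ gives $d_+^{(1)}\geq d_+^{(0)}$, and letting $t\to0+$ gives $d_-^{(1)}\leq d_-^{(0)}$. Subtracting yields the inequality of Thurston norms. If the norms are equal, then $d_+^{(1)}=d_+^{(0)}$. Dividing (1) by this common power of $t$ and letting $t\to+\infty$ yields the inequality of leading coefficients.

Finally, $f^*$ is injective on $H^1(\,\cdot\,;\Q)$ because $f$ is onto. If the first Betti numbers agree, it is bijective. A positive multiple of any fibered class of $N_1$ then lies in $f^*H^1(N_0;\Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-knots}]
If $K_0$ is trivial, its volume is zero and there is nothing to prove. Otherwise neither group is cyclic, so both knots are nontrivial. Their exteriors are irreducible with incompressible torus boundary, and both have first Betti number $1$. Apply Theorem \ref{main-manifolds}(2).
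\end{proof}

\section{Examples}\label{Sec-example}

The first example shows that Theorem \ref{main-groups} has content where mapping degrees say nothing.

\begin{example}
Let $H$ be a handlebody, and let $h$ be an orientation-preserving homeomorphism of $H$ that fixes a disk in $\partial H$ pointwise. Let $\Sigma$ be the closure of the complement of this disk in $\partial H$, and let $N_h$ be the mapping torus of $h|_\Sigma$. The inclusion induces an epimorphism of free groups $\pi_1(\Sigma)\to\pi_1(H)$ that commutes with the action of $h$. If $\varphi$ is the automorphism of $\pi_1(H)$ induced by $h$, Theorem \ref{main-groups} gives
$$\Vol(N_h)\ \geq\ -6\pi\,\rho^{(2)}(G_\varphi).$$
The right-hand side depends only on $\varphi$. In particular, it is unaffected when $h$ is composed with an arbitrary product of twists along meridian disks that miss the fixed disk.

Every automorphism of $\pi_1(H)$ arises from such an $h$, since the Nielsen generators are realized by half-twists and slides of handles. If $\varphi$ is the monodromy of a fibered knot $K$, we obtain $\Vol(N_h)\geq\Vol(S^3\setminus K)$ for every realization $h$. The epimorphism from $\pi_1(N_h)$ to the knot group kills $\partial\Sigma$, so the peripheral subgroup has cyclic image. Any proper map inducing this epimorphism therefore has degree zero.
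\end{example}

The second example shows that the derivatives with respect to $Y$ have to be discarded in Theorem \ref{Jacobian}.

\begin{example}
For $y\in Y$, the derivative $\partial(y^2)/\partial y$ equals $1+y$, and $q(1+y)=2$. We have
$$\Delta_F(1+y)=\int_\T\log(3+z+z^{-1})\,dz=\log\frac{3+\sqrt5}2\ <\ \log5=\Delta_{F_0}(2).$$
A path can cross a folded loop twice in the same direction, so total unimodularity fails for such columns.

The same phenomenon occurs for $3$-manifolds. For the figure-eight knot exterior, the full torsion at $t=1$ is $e^{\Vol/6\pi}\approx1.114$. If the coefficients of the same chain complex are pushed forward to the abelianization, the torsion at $t=1$ becomes the Mahler measure of $z^2-3z+1$, which is about $2.618$. Thus Theorem \ref{main-manifolds} is not a statement about changing coefficients in one complex. It compares the complex of the source with that of the target, each over its own fundamental group.
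\end{example}

\end{document}
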